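\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Free Streaming for Boltzmann and Landau Equations]
{Free-Streaming Asymptotics for Large Solutions of the Boltzmann and Landau Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a gas of finite mass expanding into three-dimensional vacuum, governed by the Boltzmann equation, with or without angular cut-off, or by the Landau equation.
Convergence of such a gas to free streaming has been established in perturbative regimes.
We prove that, for collision kernels of homogeneity $\gamma>-2$, every renormalized solution with the natural moment and entropy bounds approaches a free solution strongly in $L^1$.
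No smallness, regularity or uniqueness is assumed.
We also show that every state of finite mass, second moments and entropy is the incoming state of a solution defined for all times, and that this fails for $\gamma\leq-2$.
\end{abstract}

\maketitle

\section{Introduction}

This work concerns a long-standing question of kinetic theory: what becomes of a cloud of gas released into empty space?
Collisions drive the cloud towards a Maxwellian, while free flight spreads it out and makes collisions rarer.
For all but the softest interactions one expects the second effect to win.
The gas should then end up streaming freely, with a profile that need not be Maxwellian.

Mathematically, the phase space density $f(t,x,v)\geq0$ solves
\begin{equation}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad x,v\in\R^3,
\label{eq}
\end{equation}
where $Q$ is the collision operator of Boltzmann or of Landau. The question is whether $f(t,x+tv,v)$ has a limit as $t\to+\infty$.
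Global solutions for large data have been available since the work of DiPerna and Lions \cite{DL}.
However, the answers to the question known to us concern solutions close to vacuum or to a special Maxwellian solution; they are reviewed in the next section.

Our main result, Theorem \ref{thm1}, gives an affirmative answer for data of arbitrary size.
It covers hard spheres, the repulsive potentials $r^{-n}$ with $n>4/3$ without cut-off, and the Landau equation with moderately soft potentials.

The approach comes from an unrelated problem.
Smyshlyaev and Kamotski \cite{SK} proved that a whispering gallery wave leaves an inflection point of a boundary as a ``searchlight'' beam.
They use a pseudoconformal change of variables, going back to Babich and Smyshlyaev, which turns $t=+\infty$ into a finite time and the unknown amplitude into the value of the solution at that time.
A boundary flux of definite sign gives a priori bounds, compactness gives convergence along a sequence of times, and a separate argument extends this to the full limit.
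We follow the same plan.
The part of the boundary flux is played by the non-negative terms in the renormalized equation.
The step that does not carry over is compactness, because no norm that controls oscillations is known to stay bounded.
It is replaced by an estimate at a scale that shrinks as the final time is approached, Lemma \ref{lem3}.

Section \ref{sect2} describes the problem and its background and states Theorem \ref{thm1}.
Section \ref{sect3} treats incoming states, the resulting scattering relation and the threshold $\gamma=-2$.
Theorem \ref{thm1} is proved in Section \ref{sect4}.

\section{Formulation, background, and the main result}\label{sect2}

Write $z=v-v_*$, $f_*=f(v_*)$, $f'=f(v')$, and so on. The Boltzmann operator is
\[
Q(f,f)=\int_{\R^3}\int_{S^2}B\,(f'f'_*-ff_*)\,d\sigma\,dv_*,\qquad B=|z|^\gamma b(\cos\theta),
\]
where $v'=\frac12(v+v_*+|z|\sigma)$, $v'_*=\frac12(v+v_*-|z|\sigma)$ and $\cos\theta=\sigma\cdot z/|z|$.
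As usual, $b$ is symmetrized so as to vanish for $\theta>\pi/2$; we assume it positive for $0<\theta\leq\pi/2$.
We consider three cases, each with an order $2\nu$.

\begin{itemize}
\item[(C)] \emph{Boltzmann with cut-off:} $b$ is integrable on $S^2$, $-3<\gamma\leq1$, and $\nu=0$.
\item[(N)] \emph{Boltzmann without cut-off:} $b$ is continuous for $0<\theta\leq\pi/2$, and $b(\cos\theta)\sin\theta\sim K\theta^{-1-2\nu}$ as $\theta\to0$, where $K>0$, $0<\nu<1$, $\gamma>-3$ and $\gamma+2\nu<2$.
\item[(L)] \emph{Landau:} $-3\leq\gamma<0$, $\nu=1$, and
\[
Q(f,f)=\nabla_v\cdot\int a(z)\bigl(f_*\nabla f-f(\nabla f)_*\bigr)dv_*,\qquad a(z)=|z|^{\gamma}\bigl(|z|^2I-z\otimes z\bigr).
\]
\end{itemize}
Hard spheres fall under (C) with $\gamma=1$. The potential $r^{-n}$, $n>1$, falls under (N) with $\gamma=1-4/n$ and $\nu=1/n$.

The entropy is $H(f)=\iint f\log f\,dx\,dv$. The entropy production of a function $h(v)$ is
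\[
D(h)=\frac14\iiint B\,(h'h'_*-hh_*)\log\frac{h'h'_*}{hh_*}\,d\sigma\,dv_*\,dv
\]
in cases (C) and (N), and $D(h)=2\iint|a(z)^{1/2}(\nabla-\nabla_*)\sqrt{hh_*}|^2dv_*dv$ in case (L).
The natural class of states is
\[
\mathcal X=\Bigl\{h\geq0:\ \iint h\,(1+|x|^2+|v|^2+|\log h|)\,dx\,dv<\infty\Bigr\}.
\]
Free streaming is the group $S(t)h(x,v)=h(x-tv,v)$, which is isometric and strongly continuous in $L^1(\R^6)$ and in $L^2(\R^6)$.

Renormalized solutions were introduced in \cite{DL} for (C). Renormalized solutions with defect measure were introduced in \cite{AV} for (N), and in \cite{V} for (L), see also \cite{AV2}.
Let $J=[t_0,\infty)$ with $t_0\leq0$, or $J=\R$.
We call such a solution on $J$ \emph{admissible} if $t\mapsto f(t)$ is weakly continuous in $L^1$, its mass is constant, and
\begin{equation}
\Lambda:=\sup_{t\in J}\iint f\,\bigl(1+|v|^2+|x-tv|^2+|\log f|\bigr)dx\,dv+\int_J\!\int D(f)\,dx\,dt<\infty .
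\label{bounds}
\end{equation}

We use only one consequence of the renormalized formulations, and only for $\gamma>-2$. Put
\[
\beta_\delta(f)=\frac f{1+\delta f},\qquad 0<\delta\leq1 .
\]
For a test function $\varphi(v)$, set $\mathcal T\varphi=0$ in case (C), and
\[
\mathcal T\varphi=\int_{S^2}B\,(\varphi(v')-\varphi(v))\,d\sigma,\qquad
\mathcal T\varphi=a(z):\nabla^2\varphi(v)-4|z|^\gamma z\cdot\nabla\varphi(v)
\]
in cases (N) and (L) respectively. The integral is a principal value at $\theta=0$.
Then there is a constant $c_0$, depending only on the kernel, such that in the sense of distributions
\begin{equation}
(\partial_t+v\cdot\nabla_x)\beta_\delta(f)\geq\mathcal R(f),\qquad
\langle\mathcal R(f),\varphi\rangle:=\iint f_*\,\beta_\delta(f)\bigl(\mathcal T\varphi-c_0|z|^\gamma\varphi\bigr)dv_*dv .
\label{super}
\end{equation}

Let us recall why. By definition, the left-hand side of \eqref{super} is at least $\beta_\delta'(f)Q(f,f)$.
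In case (C) one drops the gain term and uses $f\beta_\delta'\leq\beta_\delta$.
In cases (N) and (L), $\beta_\delta'(f)Q(f,f)$ is defined as the sum of three terms: the term with $\mathcal T$, a term that is non-negative because $\beta_\delta$ is concave, and a constant multiple of $(f\beta_\delta'-\beta_\delta)(|\cdot|^\gamma*_vf)$.
One drops the second and uses $|f\beta'_\delta-\beta_\delta|\leq\beta_\delta$ in the third.

We quote three known results. The first two, existence and weak stability, are in \cite{DL,DL2} for (C), in \cite{AV} for (N), and in \cite{V,AV2} for (L). They are not needed for Theorem \ref{thm1}.

\begin{itemize}
\item[(E)] For $f_0\in\mathcal X$ and $t_0\leq0$ there is an admissible solution on $[t_0,\infty)$ with $f(t_0)=f_0$, for which
\[
\iint|v|^2f,\qquad\iint|x-tv|^2f,\qquad H(f(t))+\int_{t_0}^t\!\int D(f)
\]
never exceed their values at $t_0$. (The two moment inequalities pass from the approximate solutions to the limit by Fatou's lemma.)
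\item[(S)] A sequence of admissible solutions on $[t_0,\infty)$ with bounded $\Lambda$ has a subsequence converging to an admissible solution, weakly in $L^1((t_0,T)\times\R^6)$ for every $T$. The integral of $D(f)$ over a time interval and over $x$ is lower semicontinuous under this convergence.
\item[(R)] In cases (N) and (L), let $L,R\geq1$ and let $h(v)\geq0$ satisfy $\int h\geq1/L$ and $\int h(1+|v|^2+|\log h|)\leq L$. Then
\[
\|\sqrt h\|^2_{H^\nu(|v|<R)}\leq C(L,R)\,(1+D(h)).
\]
\end{itemize}
For (N), estimate (R) is the main theorem of \cite{ADVW}, applied to the smaller kernel $c|z|^2e^{-|z|^2}b(\cos\theta)$. For (L) it is due to Desvillettes \cite{Des}.

In the cut-off case, global solutions near vacuum were constructed by Illner and Shinbrot \cite{IS}.
Their convergence to free solutions, in general non-Maxwellian, was studied by Toscani \cite{Tos} and Lu \cite{Lu}; see \cite{CSZ} for a recent small-data result in critical spaces.
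Bardos, Gamba, Golse and Levermore \cite{BGGL} developed a complete scattering theory, with wave operators at both ends, near global Maxwellians of small mass.
For the Landau equation with $-2<\gamma<0$, Luk \cite{Luk} proved that small, regular, localized solutions approach free solutions.
Chaturvedi \cite{Ch} proved the stability of vacuum without cut-off, and He and Li \cite{HL} studied scattering without cut-off near travelling Maxwellians.
For large data, the bounds \eqref{bounds} are known to imply dispersion, see \cite{Per} and the survey \cite{Vrev}, but this does not produce an asymptotic profile.
Recent work on renormalized solutions includes the removal of the defect measure for hard potentials \cite{LN} and non-uniqueness for hard spheres on the torus \cite{OAI}.
The latter is a reason to prove statements about every admissible solution.

For $t\neq0$ introduce
\begin{equation}
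s=-\frac1t,\qquad q=\frac xt,\qquad p=tv-x,\qquad g(s,q,p)=f(t,x,v).
\label{transf}
\end{equation}
The map $(x,v)\mapsto(q,p)$ preserves Lebesgue measure, and
$\partial_s+p\cdot\nabla_q=t^2(\partial_t+v\cdot\nabla_x)$.
At fixed $(t,x)$, the passage from $v$ to $p$ is a translation and a dilation, which multiplies $Q$ and $\mathcal R$ by $|t|^{-3-\gamma}$.
Hence \eqref{super} becomes
\begin{equation}
(\partial_s+p\cdot\nabla_q)\beta_\delta(g)\geq\kappa(s)\,\mathcal R(g),\qquad\kappa(s)=|s|^{1+\gamma},
\label{superg}
\end{equation}
with $p$ as the velocity variable and $z=p-p_*$.
Since $v=q-sp$, the bounds \eqref{bounds} give, for $0<|s|\leq1$,
\begin{equation}
\iint g\,(1+|q|^2+|p|^2+|\log g|)\,dq\,dp\leq5\Lambda,\qquad
\int\kappa(s)\mathcal D(s)\,ds\leq\Lambda,
\label{boundsg}
\end{equation}
where $\mathcal D(s)=\int D(g(s,q,\cdot))\,dq$. Finally,
\begin{equation}
\bigl(S(-s)g(s)\bigr)(q,p)=\bigl(S(-t)f(t)\bigr)(-p,q).
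\label{dict}
\end{equation}
Thus $S(-t)f(t)$ converges in $L^1$ as $t\to\pm\infty$ if and only if $g(s)$ does so as $s\to\mp0$.
The weight $\kappa$ is integrable at $s=0$ exactly when $\gamma>-2$.

\begin{theorem}\label{thm1}
Let $\gamma>-2$, and let $f$ be an admissible solution in any of the cases {\rm(C)}, {\rm(N)}, {\rm(L)}.
Then there is a unique $f_+\in\mathcal X$ such that
\begin{equation}
\|f(t)-S(t)f_+\|_{L^1(\R^6)}\to0\qquad\mbox{as }t\to+\infty .
\label{main}
\end{equation}
In particular $f_+$ carries the whole mass, and the density $\rho=\int f\,dv$ satisfies
\begin{equation}
\int_{\R^3}\Bigl|\,t^3\rho(t,t\xi)-\int f_+(x,\xi)\,dx\Bigr|\,d\xi\to0 .
\label{dens}
\end{equation}
In case {\rm(C)} the norm in \eqref{main} is at most $C/\log t$ for $t\geq2$, where $C$ depends only on $\Lambda$ and the kernel.
\end{theorem}

\begin{remark}
The transformation \eqref{transf} is the phase space counterpart of the one in \cite{SK}, and it is not new.
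It expresses the projective symmetry of free motion, cf.\ \cite{Serre}. It was used for the scattering of small Vlasov--Poisson solutions in \cite{FOPW}, and a related rescaling is used in \cite{HL}.
For the nonlinear Schr\"odinger equation, large-data scattering in $L^2$ was obtained from the pseudoconformal transformation by Tsutsumi and Yajima \cite{TY}.
\hfill$\Box$
\end{remark}

\begin{remark}
Case (C) is much the simplest. It needs only the lower bound through the loss term, familiar from \cite{DL}, although we do not know of a statement of it in the literature.
In cases (N) and (L) the collision operator loses derivatives, and \eqref{superg} directly gives only weak convergence.
Moreover \eqref{boundsg} allows $\mathcal D(s)$ to blow up as $s\to0$, so (R) gives no compactness.
What saves the situation is a coincidence of scales.
After time $s$, collisions displace $p$ by about $\ell=|s|^{(\gamma+2)/2\nu}$.
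On the other hand, the entropy still to be produced after time $s$ tends to zero, and this makes $g(s)$ regular on a scale slightly larger than $\ell$.
\hfill$\Box$
\end{remark}

\section{Further consequences: incoming states, the scattering relation and the threshold}\label{sect3}

Theorem \ref{thm1} assigns an outgoing state to each solution. At the other end, $t=-\infty$, the state can be prescribed.
As in \cite{SK}, we solve Cauchy problems posed at a distant time and send that time to infinity.

\begin{theorem}\label{thm2}
Let $\gamma>-2$. In each of the cases {\rm(C)}, {\rm(N)}, {\rm(L)}, and for every $f_-\in\mathcal X$, there is an admissible solution on $\R$ such that
$\|f(t)-S(t)f_-\|_{L^1}\to0$ as $t\to-\infty$, and
\begin{equation}
H(f(t))+\int_{-\infty}^t\int D(f)\,dx\,dt'\leq H(f_-)\qquad\mbox{for all }t.
\label{entr}
\end{equation}
\end{theorem}

\begin{proof}
We may assume that the mass $M$ of $f_-$ is positive.
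Let $f_n$ be given by (E) with $t_0=-n$ and $f_n(-n)=S(-n)f_-$.
The integrals of $|v|^2f_n$ and $|x-tv|^2f_n$ are bounded by the second moments of $f_-$, and $f_n$ satisfies \eqref{entr} with lower limit $-n$.
For $w\geq0$ one has $h|\log h|\leq h\log h+2wh+Ce^{-w/2}$.
Taking $w=|v|^2+|x-tv|^2$, we see that $\Lambda$ is bounded uniformly in $n$.
By (S) and a diagonal argument, a subsequence converges to an admissible solution $f$ on $\R$.

The entropy is convex, and weakly lower semicontinuous on sets with bounded second moments.
So we may average the inequality for $f_n$ over a short time interval, let $n\to\infty$, and then shrink the interval using the weak continuity of $f$. This gives \eqref{entr}.

Now use \eqref{transf} for $t<0$, and put $g_-(q,p)=f_-(-p,q)$. By \eqref{dict}, $g_n(1/n)=S(1/n)g_-\to g_-$ in $L^1$.
Apply inequality \eqref{weakg} of Lemma \ref{lem2} below to $g_n$, with $s_1=1/n$.
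It is linear in $g_n$, so the same averaging gives, for $0\leq\varphi\in C_c^\infty(\R^6)$ and $0<s\leq1$,
\[
\iint g(s)\varphi\geq\iint g_-\varphi-\frac{C\|\varphi\|_\infty}{\log(2/\delta)}-C_{\varphi,\delta}\int_0^s(1+\kappa).
\]
Let $s\to+0$ and then $\delta\to0$. Every weak $L^1$ limit point of $g(s)$ is then at least $g_-$.
It also has mass $M$, so it equals $g_-$. By \eqref{boundsg} and the Dunford--Pettis theorem, $g(s)\rightharpoonup g_-$.

Finally, the Csisz\'ar--Kullback--Pinsker inequality, applied to $g(s)$ and to $g_-$ relative to their mean, gives
\[
\frac1{4M}\|g(s)-g_-\|_{L^1}^2\leq H(g(s))+H(g_-)-2H\Bigl(\frac{g(s)+g_-}2\Bigr).
\]
By \eqref{entr}, $H(g(s))\leq H(g_-)$. By lower semicontinuity, the right-hand side therefore has a non-positive upper limit as $s\to+0$.
\end{proof}

Say that $f_-$ \emph{scatters into} $f_+$ if they are the limits of $S(-t)f(t)$, as $t\to-\infty$ and $t\to+\infty$, for one admissible solution satisfying \eqref{entr}.
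Since uniqueness is not available, this is a relation rather than an operator. Theorems \ref{thm1} and \ref{thm2} give the following large-data counterpart of the scattering operator of \cite{BGGL}.

\begin{corollary}
For $\gamma>-2$, every $f_-\in\mathcal X$ scatters into some $f_+\in\mathcal X$ of the same mass, and
\[
H(f_+)+\int_\R\int D(f)\,dx\,dt\leq H(f_-).
\]
\end{corollary}

The restriction on $\gamma$ in Theorem \ref{thm2} cannot be relaxed. For softer interactions, including the Landau--Coulomb case $\gamma=-3$, only very special asymptotic states can occur.

\begin{theorem}\label{thm3}
Let $\gamma\leq-2$, and let $f$ be an admissible solution such that $S(-t)f(t)\to h$ in $L^1$ as $t\to+\infty$ or as $t\to-\infty$.
Then, for almost every $v$, the function $h(\cdot,v)$ is either zero or an isotropic Gaussian in $x$.
\end{theorem}

\begin{proof}
Now $\kappa$ is not integrable at $0$, while $\kappa\mathcal D$ is. So $\mathcal D(s_n)\to0$ along a sequence $s_n\to0$ on the relevant side.
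Also $g(s_n)\to g_0$ in $L^1$, where $g_0(q,p)=h(-p,q)$.
Along a subsequence, for almost every $q$, we have $g(s_n,q,\cdot)\to g_0(q,\cdot)$ in $L^1(\R^3)$ and $D(g(s_n,q,\cdot))\to0$.

The functional $D$ is lower semicontinuous under $L^1$ convergence.
For the Boltzmann operator this is Fatou's lemma.
For the Landau operator, $\sqrt{gg_*}$ converges in $L^2$, so its derivatives converge as distributions off the diagonal $p=p_*$.
Hence $D(g_0(q,\cdot))=0$.
By the equality case of the $H$-theorem, see \cite{Vrev}, $g_0(q,\cdot)$ is zero or a Maxwellian in $p$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sect4}

Throughout this section $\gamma>-2$, and we work with $g(s)$ for $0<|s|\leq1$.
Constants may depend on $\Lambda$ and on the kernel.
By \eqref{boundsg} the family $\{g(s)\}$ is tight and uniformly integrable.
Splitting at $g=\delta^{-1/2}$ gives
\begin{equation}
0\leq\beta_\delta(g)\leq\min(g,1/\delta),\qquad\|g(s)-\beta_\delta(g(s))\|_{L^1}\leq\frac C{\log(2/\delta)} .
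\label{trunc}
\end{equation}

Let $\mathcal G$ be the set of Lebesgue points of the $L^1$-valued function $s\mapsto g(s)$.
It has full measure, and its elements are Lebesgue points of every $\beta_\delta(g)$.
So distributional relations for $\beta_\delta(g)$ may be integrated between any two points of $\mathcal G$ of the same sign.

Fix $\chi\in C_c^\infty(\R^3)$ with $0\leq\chi\leq1$, $\chi(\eta)=1$ for $|\eta|\leq1$, and $\chi(\eta)=0$ for $|\eta|\geq2$.
Let $P_\lambda$ be the Fourier multiplier $\chi(\lambda\eta)$, where $\eta$ is dual to $p$.
The notation $\nabla_p^k\cdot F$ stands for the $k$-fold divergence of a tensor of rank $k$.
The first lemma collects the a priori estimates.

\begin{lemma}\label{lem1}
Let $0\leq\zeta\in C_c^\infty(\R^3_p)$, $0<\delta\leq1$ and $u=\beta_\delta(g)$. The constants below may depend on $\zeta$ and $\delta$, but not on $\lambda\in(0,1]$.
\begin{enumerate}
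\item[(i)] For each $\lambda$ there are measures $F_0,F_1,F_2$ in $(s,q,p)$ such that
\[
\zeta\kappa\mathcal R(g)=\sum_{k=0}^2\nabla_p^k\cdot F_k,\qquad
|F_k|(I\times\R^6)\leq C\lambda^{k-2\nu}\int_I\kappa\,ds
\]
for every interval $I$.
\item[(ii)] The distribution $m=(\partial_s+p\cdot\nabla_q)u-\kappa\mathcal R(g)$ is a non-negative measure, and $\zeta m$ is finite on $(-1,0)\times\R^6$.
\item[(iii)] In cases {\rm(N)} and {\rm(L)}, for all $L\geq1$ and almost all $s$,
\[
\|(1-P_\lambda)(\zeta u(s))\|_{L^2}^2\leq C_L\lambda^{2\nu}\bigl(1+\mathcal D(s)\bigr)+CL^{-2/5}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta$ be supported in $\{|p|<R\}$.

\emph{(i).} It suffices to represent $\kappa\mathcal R(g)$ in this form on $\{|p|<R\}$.
Indeed, moving $\zeta$ under the derivatives produces only terms of lower order $j<k$, and $\lambda^{k-2\nu}\leq\lambda^{j-2\nu}$.

For $-3<\alpha\leq2$ we have $\int_{|p|<R+1}|p-p_*|^\alpha dp\leq C(1+|p_*|^2)$. Since $u\leq1/\delta$, \eqref{boundsg} gives
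\begin{equation}
\int\!\!\int\!\!\int_{|p|<R+1}g_*\,|z|^\alpha\,dp\,dp_*\,dq\leq C,\qquad
\int\!\!\int\!\!\int_{|p|<R+1}g_*\,u\,|z|^\alpha\,dp\,dp_*\,dq\leq C .
\label{basic}
\end{equation}
With $\alpha=\gamma$ this handles the term containing $c_0$, and hence case (C).
With $\alpha=\gamma+1$ and $\alpha=\gamma+2$ it handles case (L), where $\lambda^{k-2\nu}\geq1$.

In case (N), note that $|p'-p|=|z|\sin(\theta/2)$, and that the mean of $p'-p$ over the azimuthal angle is $-z\sin^2(\theta/2)$.
Taylor's formula gives
\begin{multline*}
\mathcal T\varphi=\int_{|p'-p|>\lambda}B\,(\varphi(p')-\varphi(p))\,d\sigma
+\nabla\varphi(p)\cdot\int_{|p'-p|\leq\lambda}B\,(p'-p)\,d\sigma\\
+\int_{|p'-p|\leq\lambda}\int_0^1(1-r)B\,\nabla^2\varphi\bigl(p+r(p'-p)\bigr):(p'-p)^{\otimes2}\,dr\,d\sigma .
\end{multline*}
After multiplication by $\kappa g_*u$ and integration, the three terms are integrals of $\varphi$, $\nabla_p\varphi$ and $\nabla_p^2\varphi$ against measures.
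From $b(\cos\theta)\sin\theta\leq C\theta^{-1-2\nu}$ we get
\begin{align*}
\int_{|p'-p|>\lambda}B\,d\sigma&\leq C\lambda^{-2\nu}|z|^{\gamma+2\nu},\\
\Bigl|\int_{|p'-p|\leq\lambda}B\,(p'-p)\,d\sigma\Bigr|
&\leq C|z|^{\gamma+1}\min\Bigl(1,\frac\lambda{|z|}\Bigr)^{2-2\nu}
\leq C\lambda^{1-2\nu}\bigl(|z|^\gamma+|z|^{\gamma+2\nu}\bigr),\\
\int_{|p'-p|\leq\lambda}B\,|p'-p|^2d\sigma
&\leq C|z|^{\gamma+2}\min\Bigl(1,\frac\lambda{|z|}\Bigr)^{2-2\nu}
\leq C\lambda^{2-2\nu}|z|^{\gamma+2\nu}.
\end{align*}
If $\varphi$ is supported in $\{|p|<R\}$, then only $|p|<R+1$ contributes to any of these terms, except the one with $\varphi(p')$. For all the others, \eqref{basic} gives the stated bounds.

For the remaining term we use $u\leq1/\delta$ and the change of variables $p\mapsto p'$ of \cite{ADVW}.
For fixed $p_*$ and $\theta$ we have $|p'-p_*|=|z|\cos(\theta/2)$.
By rotational symmetry, this change of variables, averaged over the azimuth, multiplies Lebesgue measure by $\cos^{-3}(\theta/2)\leq2^{3/2}$. Therefore
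\begin{align*}
\iint B\,\mathbf 1_{|p'-p|>\lambda}\mathbf 1_{|p'|<R}\,d\sigma\,dp
&\leq C\int_{|p|<R}|z|^\gamma\int b\,\mathbf 1_{|z|\tan(\theta/2)>\lambda}\,d\sigma\,dp\\
&\leq C\lambda^{-2\nu}\int_{|p|<R}|z|^{\gamma+2\nu}dp ,
\end{align*}
and the first bound in \eqref{basic} applies.

\emph{(ii).} By \eqref{superg}, $m$ is a non-negative distribution and hence a measure.
Test it with $\vartheta(s)\chi(q/N)\zeta(p)$, where $\vartheta\in C_c^\infty(-1,0)$, $0\leq\vartheta\leq1$ and $\|\vartheta'\|_{L^1}\leq2$.
By $u\leq g$, by (i) with $\lambda=1$, and by the integrability of $\kappa$, the result is bounded independently of $\vartheta$ and $N\geq1$.
Now let $\vartheta\to1$ and $N\to\infty$.

\emph{(iii).} Call $q$ good if $h=g(s,q,\cdot)$ satisfies the hypotheses of (R). The set of good $q$ has measure at most $L\Lambda$.
We have $u=\Theta(\sqrt g)$, where $\Theta(y)=y^2/(1+\delta y^2)$ is Lipschitz and $\Theta(0)=0$.
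So for good $q$
\[
\|(1-P_\lambda)(\zeta u)\|_{L^2_p}^2\leq C\lambda^{2\nu}\|\zeta u\|^2_{H^\nu_p}\leq C_L\lambda^{2\nu}\bigl(1+D(g(s,q,\cdot))\bigr).
\]
Integration over the good $q$ gives the first term.

For the other $q$ we use $\|1-P_\lambda\|\leq1$ on $L^2_p$.
The set where $\int g\,dp<1/L$ contributes at most $C(N^3/L+N^{-2})$, as one sees by splitting at $|q|=N$; take $N=L^{1/5}$.
The set where $\int g(1+|p|^2+|\log g|)\,dp>L$ has measure at most $C/L$, and $\int(\zeta u)^2dp\leq C$ there.
\end{proof}

These estimates already give weak limits.

\begin{lemma}\label{lem2}
Let $0\leq\varphi\in C_c^\infty(\R^6)$, and let $s_1<s_2$ have the same sign. Then for every $\delta\in(0,1]$
\begin{equation}
\iint g(s_2)\varphi\geq\iint g(s_1)\varphi-\frac{C\|\varphi\|_\infty}{\log(2/\delta)}-C_{\varphi,\delta}\int_{s_1}^{s_2}(1+\kappa)\,ds .
\label{weakg}
\end{equation}
There are $g_0,u_0\in L^1(\R^6)$ such that, weakly in $L^1$,
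\begin{equation}
g(s)\rightharpoonup g_0,\qquad\beta_1(g(s))\rightharpoonup u_0\qquad\mbox{as }s\to-0,\ s\in\mathcal G .
\label{weaklim}
\end{equation}
\end{lemma}

\begin{proof}
Test \eqref{superg} with $\varphi$, and use Lemma \ref{lem1}(i) with $\lambda=1$ and with $\zeta=1$ near the support of $\varphi$. For $s_1,s_2\in\mathcal G$ this gives
\begin{equation}
\iint\beta_\delta(g(s_2))\varphi\geq\iint\beta_\delta(g(s_1))\varphi-C_{\varphi,\delta}\int_{s_1}^{s_2}(1+\kappa)\,ds .
\label{weaku}
\end{equation}
Together with \eqref{trunc} this proves \eqref{weakg} on $\mathcal G$, and weak continuity extends it to all $s_1,s_2$.

In \eqref{weakg} let $s_2\to-0$, then $s_1\to-0$, then $\delta\to0$.
We find that the lower limit of $\iint g(s)\varphi$ is at least its upper limit, so the limit exists.
The same follows from \eqref{weaku} for $\beta_1(g(s))$, $s\in\mathcal G$.
Both families are relatively weakly compact in $L^1$, which proves \eqref{weaklim}.
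\end{proof}

The next lemma is the key step. It bounds the distance from a solution of a transport equation to a smoothed version of its final value.
The transfer of regularity from $p$ to $q$ in its proof is in the spirit of the hypoelliptic estimates of Bouchut \cite{Bou}.
Here the sources are only measures, and the constants must not depend on the two scales $\lambda$ and $\tau$.

Given $\lambda,\tau>0$, let $\xi$ be dual to $q$ and put $\chi_j(\xi)=\chi(2^{-j-3}\lambda\tau\xi)$.
Let $\Pi_0$ be the multiplier $\chi_0$, and let $\Pi_j$ be the multiplier $\chi_j-\chi_{j-1}$ for $j\geq1$.

\begin{lemma}\label{lem3}
Let $U\in L^\infty((-3\tau,0);L^1\cap L^2(\R^6))$ be supported in a bounded set of $p$ and satisfy
\[
(\partial_s+p\cdot\nabla_q)U=\sum_{k=0}^2\nabla_p^k\cdot\mu_k,\qquad
\mathfrak m:=\sum_{k=0}^2\lambda^{-k}|\mu_k|\bigl((-3\tau,0)\times\R^6\bigr)<\infty .
\]
Suppose that $U(s)\rightharpoonup U_0$ in $L^1$ as $s\to-0$ along a set of full measure. Then
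\begin{multline}
\frac1\tau\int_{-2\tau}^{-\tau}\|U(s)-P_\lambda\Pi_0S(s)U_0\|_{L^1+L^2}\,ds\\
\leq C\mathfrak m+C\Bigl(\frac1\tau\int_{-3\tau}^{-\tau}\|(1-P_\lambda)U(s)\|_{L^2}^2\,ds\Bigr)^{1/2},
\label{key}
\end{multline}
where $C$ depends only on $\chi$.
\end{lemma}

\begin{proof}
Write $P=P_\lambda$, $I=(-2\tau,-\tau)$ and $r_j=2^{-j}\tau$.
For an interval $I'$ let $\mathfrak m(I')=\sum_k\lambda^{-k}|\mu_k|(I'\times\R^6)$.

1. Let $K_j(q,p)$ be the convolution kernel of $P\Pi_j$.
It is obtained from one of two fixed Schwartz functions by an $L^1$-preserving dilation, with length scale $\lambda r_j$ in $q$ and $\lambda$ in $p$. Hence
\begin{equation}
\|(r\nabla_q+\nabla_p)^kK_j\|_{L^1}\leq C\lambda^{-k}\qquad\mbox{for }|r|\leq2r_j,\ k=0,1,2 .
\label{kernel}
\end{equation}
Fix $(s,q_0,p_0)$. The function
\[
\varphi(s',q,p)=K_j\bigl(q_0-q-(s-s')p,\ p_0-p\bigr)
\]
solves $(\partial_{s'}+p\cdot\nabla_q)\varphi=0$.
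Its integral against $U(s')$ is the value of $P\Pi_jS(s-s')U(s')$ at $(q_0,p_0)$.
Test the equation with $\varphi$ between two Lebesgue points $s_1$ and $s$ of $U$, take absolute values, and integrate in $(q_0,p_0)$.
The derivatives $\nabla_p^k\varphi$ are, up to sign, translates of the functions in \eqref{kernel} with $r=s-s'$. So
\begin{equation}
\|P\Pi_j\bigl(U(s)-S(s-s_1)U(s_1)\bigr)\|_{L^1}\leq C\,\mathfrak m(I')\qquad\mbox{if }|s-s_1|\leq2r_j,
\label{duh}
\end{equation}
where $I'$ is the closed interval with ends $s_1$ and $s$.

2. Take $j=0$ and $s\in I$, and let $s_1\to-0$.
The function $P\Pi_0S(s-s_1)U(s_1)$ converges pointwise to $P\Pi_0S(s)U_0$. By Fatou's lemma, for almost every $s\in I$,
\begin{equation}
\|P\Pi_0U(s)-P\Pi_0S(s)U_0\|_{L^1}\leq C\mathfrak m .
\label{low}
\end{equation}

3. Let $j\geq1$. The Fourier transform of $S(r)h$ is $\widehat h(\xi,\eta+r\xi)$.
On the support of the symbol of $P\Pi_j$ we have $\lambda|\eta|\leq2$ and $\lambda r_j|\xi|\geq4$, so $\lambda|\eta+r_j\xi|\geq2$.
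It follows that $P\Pi_jS(r_j)P=0$.
Thus \eqref{duh} with $s_1=s-r_j$ gives, for almost every $s\in I$ and all $j\geq1$,
\[
P\Pi_jU(s)=a_j(s)+e_j(s),\qquad a_j(s)=P\Pi_jS(r_j)(1-P)U(s-r_j),
\]
with $\|e_j(s)\|_{L^1}\leq C\mathfrak m([s-r_j,s])$. By Fubini's theorem,
\begin{equation}
\int_I\sum_{j\geq1}\|e_j(s)\|_{L^1}\,ds\leq C\sum_{j\geq1}r_j\,\mathfrak m=C\tau\mathfrak m .
\label{errs}
\end{equation}
The supports in $\xi$ of the symbols of the $\Pi_j$ have bounded overlap, and $\Pi_j$ commutes with $P$ and $S(r)$. So Plancherel's theorem gives
\begin{align}
\int_I\Bigl\|\sum_{j\geq1}a_j(s)\Bigr\|_{L^2}^2ds
&\leq C\sum_{j\geq1}\int_I\|\Pi_j(1-P)U(s-r_j)\|_{L^2}^2\,ds\nonumber\\
&\leq C\int_{-3\tau}^{-\tau}\|(1-P)U(s)\|_{L^2}^2\,ds .
\label{mains}
\end{align}

4. In $L^2$ we have $U=(1-P)U+P\Pi_0U+\sum_{j\geq1}P\Pi_jU$.
Inserting \eqref{low}, \eqref{errs} and \eqref{mains}, and using the Cauchy--Schwarz inequality in $s$, we obtain \eqref{key}.
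\end{proof}

We now choose the scale $\lambda$ and obtain strong convergence, first along a sequence and then for all times.

\begin{lemma}\label{lem4}
In cases {\rm(N)} and {\rm(L)}, $g(s)\to g_0$ strongly in $L^1(\R^6)$ as $s\to-0$.
\end{lemma}

\begin{proof}
1. Let $\zeta$ be as in Lemma \ref{lem1}, and put $U=\zeta\beta_1(g)$ and $U_0=\zeta u_0$.
By Lemma \ref{lem1}(i), (ii) and Lemma \ref{lem2}, the hypotheses of Lemma \ref{lem3} hold for all $0<\tau<1/3$ and $0<\lambda\leq1$, with $\mu_0=F_0+\zeta m$, $\mu_1=F_1$ and $\mu_2=F_2$. Set
\[
A(\tau)=\int_{-3\tau}^0\kappa\,ds,\qquad
\varepsilon(\tau)=\int_{-3\tau}^0\kappa\,(1+\mathcal D)\,ds,\qquad
\omega(\tau)=(\zeta m)\bigl((-3\tau,0)\times\R^6\bigr).
\]
All three tend to zero as $\tau\to0$, by $\gamma>-2$, \eqref{boundsg} and Lemma \ref{lem1}(ii).
Choose $\lambda=\lambda(\tau)$ by
\[
\lambda^{2\nu}=A\,\varepsilon^{-1/2}.
\]
Since $A\leq\varepsilon$, we have $\lambda^{2\nu}\leq A^{1/2}\to0$. Lemma \ref{lem1}(i) gives
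\[
\mathfrak m\leq C\lambda^{-2\nu}A+\omega=C\varepsilon^{1/2}+\omega\to0 .
\]
On $(-3\tau,-\tau)$ we have $\kappa\geq cA/\tau$. So Lemma \ref{lem1}(iii) gives
\[
\frac1\tau\int_{-3\tau}^{-\tau}\|(1-P_\lambda)U\|_{L^2}^2\,ds
\leq C_L\lambda^{2\nu}\frac\varepsilon A+CL^{-2/5}
=C_L\varepsilon^{1/2}+CL^{-2/5}.
\]
As $L$ is arbitrary, the right-hand side of \eqref{key} tends to zero with $\tau$.

The operators $P_\lambda\Pi_0$ are convolutions with an approximate identity, and $S$ is strongly continuous.
Hence $P_\lambda\Pi_0S(s)U_0\to U_0$ in $L^1$, uniformly for $|s|\leq2\tau$. We conclude that
\[
\frac1\tau\int_{-2\tau}^{-\tau}\|\zeta\,(\beta_1(g(s))-u_0)\|_{L^1+L^2}\,ds\to0\qquad\mbox{as }\tau\to0 .
\]

2. Apply this with $\zeta=\chi(p/n)$, $n=1,2,\dots$. We obtain $s_n\in\mathcal G$, $s_n\to-0$, such that $\beta_1(g(s_n))\to u_0$ locally in measure, and almost everywhere after passing to a subsequence.
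Since $\beta_1$ is strictly increasing, $g(s_n)$ converges almost everywhere, to a finite limit by Fatou's lemma.
By Vitali's theorem it converges in $L^1$. The limit is $g_0$ by \eqref{weaklim}, and therefore
\begin{equation}
u_0=\beta_1(g_0).
\label{ident}
\end{equation}

3. The weak limits in \eqref{weaklim} do not depend on any sequence, so \eqref{ident} now gives information on all times. We have the identity
\[
\frac{(g-g_0)^2}{(1+g)(1+g_0)^2}=\beta_1(g_0)-\beta_1(g)+\beta_1'(g_0)(g-g_0).
\]
By \eqref{weaklim} and \eqref{ident}, the integral of the right-hand side over $\R^6$ tends to zero as $s\to-0$ in $\mathcal G$.
Hence $g(s)\to g_0$ locally in measure, and in $L^1$ by Vitali's theorem, as $s\to-0$ in $\mathcal G$.

Finally, $s\mapsto\|g(s)-g_0\|_{L^1}$ is lower semicontinuous because $g$ is weakly continuous, and $\mathcal G$ is dense.
So the restriction $s\in\mathcal G$ can be dropped.
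\end{proof}

It remains to treat the cut-off case, where no regularity is available but none is needed.

\begin{lemma}\label{lem5}
In case {\rm(C)}, $G(s)=S(-s)g(s)$ satisfies
\[
\|G(s_1)-G(s_2)\|_{L^1}\leq\frac C{\log(1/|s_1|)}\qquad\mbox{for }-\tfrac12\leq s_1<s_2<0 .
\]
\end{lemma}

\begin{proof}
Here \eqref{superg} implies $\partial_s\beta_\delta(G)\geq-\kappa\,S(-s)h$, where $h=c_0\delta^{-1}|\cdot|^\gamma*_pg$.
For $R\geq1$ we have $\int_{|p|<R}|p-p_*|^\gamma dp\leq CR^4(1+|p_*|)$, so
$\iint_{|p|<R}h\,dq\,dp\leq C\delta^{-1}R^4$.
For $s_1,s_2\in\mathcal G$, using $\beta_\delta(G(s_2))\leq G(s_2)$, we get
\[
G(s_1)-G(s_2)\leq G(s_1)-\beta_\delta(G(s_1))+\int_{s_1}^{s_2}\kappa\,S(-s)h(s)\,ds .
\]
We use this for $|p|<R$, and $G(s_1)-G(s_2)\leq G(s_1)$ for $|p|\geq R$.
The two functions have equal mass, so by \eqref{boundsg} and \eqref{trunc}
\[
\|G(s_1)-G(s_2)\|_{L^1}=2\iint\bigl(G(s_1)-G(s_2)\bigr)_+
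\leq C\Bigl(\frac1{\log(2/\delta)}+\frac{R^4|s_1|^{\gamma+2}}{\delta}+\frac1{R^2}\Bigr).
\]
Take $\delta=R^{-1}=|s_1|^{(\gamma+2)/6}$. Weak continuity extends the resulting bound to all $s_1,s_2$.
\end{proof}

By Lemmas \ref{lem4} and \ref{lem5}, in all three cases both $g(s)$ and $S(-s)g(s)$ converge to $g_0$ in $L^1$ as $s\to-0$.
Put $f_+(x,v)=g_0(v,-x)$. Then $f_+\in\mathcal X$ by \eqref{boundsg} and Fatou's lemma.
Relation \eqref{dict} gives \eqref{main}, with the stated rate in case (C), and \eqref{main} determines $f_+$ uniquely.
Since $\int g(s,q,p)\,dp=t^3\rho(t,tq)$, we also obtain \eqref{dens}. Theorem \ref{thm1} is proved.

\section{Concluding remarks}

For $\gamma>-2$, every admissible solution of the Boltzmann or Landau equation in the whole space ends as a free solution, and every state in $\mathcal X$ occurs as an incoming state.
The proof of Theorem \ref{thm1} uses only weak continuity, conservation of mass, the bounds \eqref{bounds} and the inequality \eqref{super}.
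It therefore applies equally to classical solutions with these properties.

Some questions remain open.
We obtain no rate in cases (N) and (L), and we do not claim that $f_+$ has the same energy as the initial datum.
For $\gamma\leq-2$, Theorem \ref{thm3} identifies the only possible strong limits, but we have not shown that a limit exists.
There the weight $\kappa$ is not integrable, and the approach to $s=0$ is a hydrodynamic limit, for which different methods seem to be needed.

\end{document}
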